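\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prp}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{cnstr}[equation]{Construction}
\newtheorem{rec}[equation]{Recollection}
\newtheorem{ntn}[equation]{Notation}
\newtheorem{exm}[equation]{Example}
\newtheorem{wrn}[equation]{Warning}
\newtheorem{nul}[equation]{}
\newtheorem*{qst}{Question}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\et}{\textup{\'et}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\sh}{\mathrm{sh}}
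\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm{m}}}
\newcommand{\Zhat}{\widehat{\ZZ}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\kbar}{\bar{k}}

\title{Reconstruction of schemes over finite fields\\ \& over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ and $Y$ be schemes of finite type over a finite field, over $\ZZ$, or more generally over a noetherian scheme $S$ with finitely generated residue fields.
We determine all admissible morphisms from the \'etale topos of $X$ to that of $Y$ over the \'etale topos of the base; equivalently, all admissible continuous functors $\Gal(X)\to\Gal(Y)$ over $\Gal(S)$.
Up to universal homeomorphism they are morphisms of schemes, except that an irreducible component lying over a finite field may also be twisted by a \emph{profinite} power of Frobenius.
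This settles Grothendieck's reconstruction conjecture for schemes of finite type over finite fields and over $\ZZ$, in the corrected form that these twists force.
It follows that the \'etale topos over $S$ determines every finite type $S$-scheme up to universal homeomorphism.

The main new ingredient is the solution of the equation $u+v=1$ in the profinite completion of the group of units of a variety over a finite field.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Let $S$ be a noetherian scheme, and let $X$ and $Y$ be $S$-schemes of finite type.

\begin{cnstr}\label{cnstr:flat}
For each $s\in S$ fix an algebraic closure $\bar\kappa(s)$ of the residue field.
Put $\bar s=\Spec\bar\kappa(s)$ and $G_s=\Aut(\bar\kappa(s)/\kappa(s))$, and write
\[
X^\flat=\coprod_{s\in S}X(\bar s),\qquad X(\bar s)=\Hom_S(\bar s,X).
\]
Maps $X^\flat\to Y^\flat$ are always required to send $X(\bar s)$ into $Y(\bar s)$.
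Such a map is \emph{algebraic} if it is induced by an $S$-morphism $X_\perf\to Y$.
Here $X_\perf\to X$ is the initial universal homeomorphism onto $X$; it is the seminormalization in characteristic $0$ and the perfection in characteristic $p$.
\end{cnstr}

A geometric morphism $\phi\colon X_\et\to Y_\et$ over $S_\et$ is \emph{admissible} if the underlying map of Zariski spaces takes constructible sets to constructible sets.
We call $\phi$ \emph{fiberwise pinned} if it takes points that are closed in their fiber over $S$ to points that are closed in their fiber.
A fiberwise pinned morphism induces a \emph{point map} $\phi^\flat\colon X^\flat\to Y^\flat$ (Construction \ref{cnstr:pointmap}).
Grothendieck's reconstruction conjecture \cite{Gro}, in the form given by Barwick, Glasman, and Haine \cite[Conjecture 14.4.4]{BGH}, predicts for $S=\Spec\ZZ$ that every admissible morphism comes from a unique morphism $X_\perf\to Y$.
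The correct answer involves a slightly larger class of maps.

\begin{dfn}\label{dfn:twisted}
A map $\varphi\colon X^\flat\to Y^\flat$ is a \emph{twisted morphism} if every irreducible component $Z$ of $X$ satisfies one of the following conditions.
\begin{itemize}
\item The restriction of $\varphi$ to $Z^\flat$ is algebraic.
\item The component $Z$ lies over a point $s\in S$ with finite residue field, and the restriction of $\varphi$ to $Z^\flat$ is $\sigma\circ f$, where $f$ is algebraic and $\sigma\in G_s\cong\Zhat$.
\end{itemize}
\end{dfn}

Say that $X$ is \emph{arithmetic} if each generic point of $X$ lies over a point of $S$ whose residue field is finitely generated or sub-$p$-adic (that is, a subfield of a finitely generated extension of some $\QQ_p$).
Every $X$ is arithmetic when $S$ is the spectrum of a finite field, of any other finitely generated field, of $\ZZ$, or of $\ZZ_p$.

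\begin{thm}[Reconstruction; \S\ref{subsec:proof}]\label{thm:main}
Let $S$ be a noetherian scheme, and let $X$ and $Y$ be $S$-schemes of finite type with $X$ arithmetic.
Then $\phi\mapsto\phi^\flat$ is an equivalence from the groupoid of fiberwise pinned geometric morphisms $X_\et\to Y_\et$ over $S_\et$ to the set of twisted morphisms $X^\flat\to Y^\flat$.
Moreover, a geometric morphism $X_\et\to Y_\et$ over $S_\et$ is fiberwise pinned if and only if it is admissible.
\end{thm}

By \cite[\S12.1]{BGH}, geometric morphisms $X_\et\to Y_\et$ are the same as continuous functors $\Gal(X)\to\Gal(Y)$ between Galois categories.
Thus Theorem \ref{thm:main} extends the Reconstruction Theorem \cite[Theorem 14.4.7]{BGH}, which concerns normal varieties over a finitely generated field of characteristic $0$.
The central new case is that of a finite field, where the statement reads as follows.

\begin{thm}[Reconstruction over finite fields; \S\ref{subsec:proof}]\label{thm:finite}
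Let $k$ be a finite field with absolute Galois group $G$ and Frobenius $\Fr\in G$.
Let $X$ and $Y$ be $k$-schemes of finite type with $X$ irreducible.
Then the continuous functors $\Gal(X)\to\Gal(Y)$ over $\mathrm{B}G$ that preserve minimal objects are classified, up to unique isomorphism, by the maps
\[
\sigma\circ f\colon X(\kbar)\to Y(\kbar),\qquad \sigma\in G,\quad f\in\Hom_k(X_\perf,Y).
\]
If $f$ is not constant, the pair $(\sigma,f)$ is unique up to the substitutions $(\sigma\Fr^{-j},\Fr^j\circ f)$ with $j\in\ZZ$.
\end{thm}

Twists create new morphisms, but they create no new isomorphisms between nonisomorphic objects.

\begin{thm}[Complete invariant; \S\ref{subsec:equiv}]\label{thm:invariant}
Let $X$ and $Y$ be arithmetic $S$-schemes of finite type; for example, any two schemes of finite type over $S=\Spec\ZZ$.
Then $X_\et$ and $Y_\et$ are equivalent over $S_\et$ if and only if $X_\perf$ and $Y_\perf$ are isomorphic over $S$.
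\end{thm}

\subsection{Reconstruction over infinite fields \& for flat schemes}

Voevodsky \cite{Voe} proved Grothendieck's conjecture for normal schemes over finitely generated fields of characteristic $0$, and \cite[Theorem 14.4.7]{BGH} is deduced from his theorem.
Carlson, Haine, and Wolf \cite{CHW} removed normality and treated all \emph{infinite} finitely generated fields; see also Berens \cite{Ber}.
Carlson and Stix \cite[Theorem A]{CS} treated sub-$p$-adic fields.
We use these results as an input, in the following form.

\begin{thm}[{\cite[Theorem 0.1]{CHW}, \cite[Theorem A]{CS}}]\label{thm:known}
Let $k$ be an infinite finitely generated field or a sub-$p$-adic field, and let $X$ and $Y$ be $k$-schemes of finite type.
Every geometric morphism $X_\et\to Y_\et$ over $(\Spec k)_\et$ that takes closed points to closed points is isomorphic, over $(\Spec k)_\et$, to the one induced by a $k$-morphism $X_\perf\to Y$.
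\end{thm}

Carlson and Stix also proved a relative theorem \cite[Theorem D]{CS}.
It requires $S$ to be Nagata and geometrically unibranch with sub-$p$-adic function fields, and it requires every irreducible component of $X$ and of $Y$ to be universally open over $S$.
In particular it covers flat $\ZZ$-schemes.

Theorem \ref{thm:main} contains all of these statements (Corollary \ref{cor:notwist}).
It adds finite ground fields and schemes with components over finite fields, and it drops the hypotheses of openness and the Nagata and unibranch hypotheses on the base.
To our knowledge the classification was open over finite fields even for $X=Y=\PP^1$.

\subsection{Finite fields \& the unit equation}

The twists in Definition \ref{dfn:twisted} cannot be avoided.

\begin{exm}\label{exm:counter}
A morphism over $S_\et$ includes a $2$-isomorphism between the two maps to $S_\et$.
The group $\Gal(\bar\FF_p/\FF_p)$ is abelian, so it acts on these $2$-isomorphisms (Construction \ref{cnstr:twist}).
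Twisting the identity of $X=\Aff^1_{\FF_p}$ gives uncountably many autoequivalences of $X_\et$ over $(\Spec\ZZ)_\et$, with pairwise distinct point maps.
The scheme $X_\perf$ has only countably many endomorphisms.
So the functor in \cite[Conjecture 14.4.4]{BGH} is not full.
Theorem \ref{thm:main} says that for schemes of finite type, twisting is the only source of failure.
\end{exm}

Voevodsky's method uses Kummer theory to turn a geometric morphism $U_\et\to(\Gm)_\et$ into an element of the profinite completion of $\OO(U)^\times$.
One must then show that its exponents are integers.
In \cite{CHW} this step uses a discrete valuation on the ground field, and a finite field has none.
A comparable integrality condition appears as a hypothesis, called \emph{inertia-rigidity}, in the work of Sa\"idi and Tamagawa on homomorphisms between Galois groups of global function fields \cite{ST}.
Creutz and Voloch \cite{CV} relate the corresponding problem for fundamental groups of curves to adelic points.
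For \emph{isomorphisms} of Galois groups of function fields there are the theorems of Uchida \cite{Uch} and Pop \cite{Pop}, which we do not use.

We obtain integrality from a Diophantine theorem.
Let $U$ be a normal integral affine scheme of finite type over a finite field $k$.
A \emph{profinite monomial} on $U$ is a function $U(\kbar)\to\kbar^\times$ of the form $f_1^{e_1}\cdots f_r^{e_r}$, with $f_i\in\OO(U)^\times$ and $e_i\in\Zhat$.

\begin{thm}[Unit equation; Theorem \ref{thm:unit}]\label{thm:introunit}
If $u$ and $1-u$ are both profinite monomials on $U$, then $u=\sigma\circ g$ for some $g\in\OO(U)^\times$ and some $\sigma\in\Gal(\kbar/k)$.
\end{thm}

For curves, this is an instance of Skolem's exponential local-global principle over function fields.
The closest earlier result we know is due to Sun \cite{Sun}, who proved such a principle for groups of units of rank one; Bartolome, Bilu, and Luca \cite{BBL} treated rank one over number fields.
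Sun also observed that the limit of the sequence $t^{p^{n!}}$ gives a solution of $u+v=1$ that is not global, and that this obstructs the usual `adelic Mordell--Lang' method \cite[\S2]{Sun}.
Theorem \ref{thm:introunit} has no restriction on rank or dimension.

\subsection{Technical overview}

Section \ref{sec:aide} collects formal properties of point maps.
Section \ref{sec:unit} proves Theorem \ref{thm:introunit} and involves no topoi.
The proof has three steps.
\begin{enumerate}
\item On the $\FF_Q$-points of $U$, exponents only matter modulo $Q-1$.
There are $(D+1)^2$ functions $u^a(1-u)^b$ with $0\le a,b\le D$, and they span a space of dimension at most $2D+1$.
For a suitable $D$, independent of $Q$, the box principle gives a linear relation among some of them whose exponents are close together.
This relation has too many zeros for its degree, so it is an identity between genuine units.
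\item The theorem of Derksen and Masser \cite{DM} on linear equations in units shows that the exponents in such an identity are sums of boundedly many powers of $p$, with bounded coefficients.
Letting $Q$ grow, powers of $u$ and $1-u$ become finite products of Galois twists of units.
\item Twists that differ by more than an integral power of Frobenius behave like independent variables.
Since the line $u+v=1$ is not a translate of a subtorus, only one twist can occur.
\end{enumerate}
Section \ref{sec:finite} deduces that point maps over finite fields are twisted morphisms.
The use of Kummer classes there follows \cite{Voe,CHW}.
Section \ref{sec:base} passes to a general base.
The plan of spreading out from the generic fiber is that of \cite{CS}, and the idea of recovering a geometric morphism from the point maps of its slices goes back to \cite{Voe}.
Descent along proper surjections is used in a similar way in \cite{CHW}.

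\subsection{Open problems}

\begin{qst}
Over $\ZZ$, is it enough in Theorem \ref{thm:main} to assume that closed points go to closed points?
Kummer theory leads from this question to the analogue of Theorem \ref{thm:introunit} for number fields, where the zero count of Lemma \ref{lem:zeros} is not available.
\end{qst}

\begin{qst}
Does Theorem \ref{thm:introunit} have an analogue for curves in abelian varieties over finite fields?
Compare \cite{CV}.
\end{qst}

\subsection{Terminology \& notations}

\begin{nul}
Throughout, $S$ is noetherian, and $X$, $Y$, $Z$ denote $S$-schemes of finite type.
Irreducible components carry their reduced structure.
Topoi are $1$-topoi.
Over a field we say \emph{pinned} for fiberwise pinned, as in \cite{CHW}.
A point of $S$ with finite residue field is closed, since an integral scheme with finite function field is a point.
\end{nul}

\begin{wrn}
The conjecture in \cite{BGH} is phrased for schemes \emph{essentially} of finite type.
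We do not treat that generality, in which admissibility is too weak a condition.
Indeed, a section of $\Gal(\overline{\QQ(t)}/\QQ(t))\to\Gal(\bar\QQ/\QQ)$ defines an admissible morphism $(\Spec\QQ)_\et\to(\Spec\QQ(t))_\et$, although there is no morphism between these schemes in that direction.
\end{wrn}

\section{Aide-m\'emoire on point maps}\label{sec:aide}

In \S\ref{subsec:alg} we show that algebraicity descends along proper surjections.
In \S\ref{subsec:pointmap} we define the point map of a geometric morphism, and in \S\ref{subsec:ops} we describe three ways of producing new geometric morphisms.

\subsection{Algebraic maps}\label{subsec:alg}

\begin{nul}\label{nul:dense}
The points of $X$ underlying the elements of $X^\flat$ are those that are closed in their fiber.
Every nonempty locally closed subset of $X$ contains such a point.
So a constructible subset of $X$ is determined by the elements of $X^\flat$ that it contains.
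Likewise, a section of an \'etale sheaf on $X$ is determined by its germs at $X^\flat$.
If $X'\to X$ is surjective and of finite type, then $X'^\flat\to X^\flat$ is surjective.
\end{nul}

\begin{rec}[{\cite[\S14.3]{BGH}, \cite[Appendix B]{Ryd}}]\label{rec:perf}
The scheme $X_\perf$ is reduced, and it is the limit of the finite universal homeomorphisms $X'\to X$.
Its formation is functorial, commutes with passage to open subsets, and turns universal homeomorphisms into isomorphisms.
Every $S$-morphism $X_\perf\to Y$ factors through one of the schemes $X'$.
Since universal homeomorphisms induce equivalences of \'etale topoi \cite[Expos\'e VIII, 1.1]{SGA4}, such a morphism induces a geometric morphism $X_\et\to Y_\et$ over $S_\et$.

The equalizer of two $S$-morphisms $X_\perf\to Y$ is a locally closed subscheme.
By \ref{nul:dense} and reducedness, an algebraic map is therefore induced by a \emph{unique} morphism $X_\perf\to Y$, and we identify the two.
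In particular, being algebraic is Zariski local on $X$.
\end{rec}

\begin{lem}\label{lem:descent}
Let $\pi\colon X'\to X$ be proper and surjective, and let $\varphi\colon X^\flat\to Y^\flat$ be a map.
If $\varphi\circ\pi$ is algebraic, then $\varphi$ is algebraic.
In particular, a map that is algebraic on each irreducible component is algebraic.
\end{lem}

\begin{proof}
By Recollection \ref{rec:perf} we may assume that $\varphi\circ\pi$ is induced by a morphism $f\colon X'\to Y$.
Let $V\subset Y$ be an affine open.
The two preimages of $f^{-1}(V)$ in $X'\times_XX'$ agree by \ref{nul:dense}.
Since $\pi$ is closed and surjective, $f^{-1}(V)$ is the preimage of an open subset of $X$.
Working locally on $X$, we may thus assume that $Y$ is affine.

Now $(\pi,f)\colon X'\to X\times_SY$ is proper.
Its image $\Gamma$ is a closed subscheme that is proper and surjective over $X$, and $\Gamma^\flat$ is the graph of $\varphi$.
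The diagonal $\Gamma\to\Gamma\times_X\Gamma$ is then surjective by \ref{nul:dense}, so $\Gamma\to X$ is radicial.
Hence $\Gamma\to X$ is a universal homeomorphism, and $X_\perf\cong\Gamma_\perf\to Y$ induces $\varphi$.
\end{proof}

\begin{nul}\label{nul:compose}
Algebraic maps are $G_s$-equivariant, and $G_s$ is abelian when $\kappa(s)$ is finite.
An algebraic map sends each irreducible component of its source into an irreducible component of its target.
It follows that a composite of twisted morphisms is a twisted morphism.
\end{nul}

\subsection{The point map of a geometric morphism}\label{subsec:pointmap}

\begin{nul}
Write $\pi_X\colon X_\et\to S_\et$ for the structure morphism.
A \emph{geometric morphism over $S_\et$} is a geometric morphism $\phi\colon X_\et\to Y_\et$ together with an isomorphism $\alpha\colon\pi_Y\phi\cong\pi_X$.
Isomorphisms of such pairs must be compatible with $\alpha$.
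The inverse image $\phi^*$ acts on subobjects of the terminal object, and so defines a continuous map $|\phi|\colon|X|\to|Y|$ over $|S|$.
\end{nul}

\begin{lem}[{\cite[\S2.1]{CS}}]\label{lem:adm}
An admissible geometric morphism over $S_\et$ is fiberwise pinned.
\end{lem}

\begin{proof}
Let $x$ be closed in $X_s$, with closure $Z$ in $X$.
Then $|\phi|(Z)\cap Y_s=\{|\phi|(x)\}$ is constructible in $Y_s$.
A constructible point of a scheme of finite type over a field is closed.
\end{proof}

\begin{rec}[{\cite[Expos\'e VIII, 7.9]{SGA4}}]\label{rec:points}
Every point of the topos $Y_\et$ comes from a geometric point $\bar y$ of $Y$.
Morphisms of points correspond to specializations, that is, to $Y$-morphisms $\bar y'\to\Spec\OO^\sh_{Y,\bar y}$.
In particular, isomorphisms of points over $y\in Y$ are isomorphisms of separable closures of $\kappa(y)$.

Suppose that $y$ is closed in $Y_s$.
Then a separable closure of $\kappa(y)$ is purely inseparable over the separable closure of $\kappa(s)$ that it contains.
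So every $\kappa(s)$-embedding of the latter in $\bar\kappa(s)$ extends uniquely to the former.
Consequently, the following groupoid is equivalent to the \emph{set} $Y(\bar s)$: its objects are the points $\xi$ of $Y_\et$ that lie over a closed point of $Y_s$, equipped with an isomorphism $\beta\colon\pi_Y\xi\cong\bar s$.
The action of $G_s$ on $Y(\bar s)$ corresponds to changing $\beta$.
\end{rec}

\begin{cnstr}\label{cnstr:pointmap}
Let $\phi\colon X_\et\to Y_\et$ be fiberwise pinned, and let $\bar x\in X(\bar s)$.
The point $\phi\circ\bar x$ lies over $\bar s$ by means of $\alpha$.
By Recollection \ref{rec:points} it is uniquely isomorphic over $\bar s$ to a unique element $\phi^\flat(\bar x)\in Y(\bar s)$.
This defines the \emph{point map} $\phi^\flat$, together with identifications
\begin{equation}\label{eq:stalks}
(\phi^*F)_{\bar x}\cong F_{\phi^\flat(\bar x)}
\end{equation}
that are natural in the sheaf $F$.
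By uniqueness, $\phi^\flat$ and \eqref{eq:stalks} are $G_s$-equivariant and compatible with composition.
For sheaves pulled back from $S$, the identification \eqref{eq:stalks} is the one given by $\alpha$.
\end{cnstr}

\begin{lem}\label{lem:faithful}
Let $\phi,\psi\colon X_\et\to Y_\et$ be fiberwise pinned.
There is at most one isomorphism $\phi\cong\psi$ over $S_\et$, and if there is one, then $\phi^\flat=\psi^\flat$.
\end{lem}

\begin{proof}
Such an isomorphism induces an isomorphism $\phi^\flat(\bar x)\cong\psi^\flat(\bar x)$ over $\bar s$ for each $\bar x\in X(\bar s)$.
By Recollection \ref{rec:points}, the two points are equal and this isomorphism is the identity.
So the isomorphism $\phi^*F\cong\psi^*F$ is determined on the stalks at $X^\flat$, and hence is determined by \ref{nul:dense}.
\end{proof}

\subsection{Fibers, slices, \& twists}\label{subsec:ops}

Let $\phi\colon X_\et\to Y_\et$ be a fiberwise pinned morphism over $S_\et$.

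\begin{cnstr}[fibers]\label{cnstr:fiber}
Let $s\in S$, and write $i\colon Y_s\to Y$ for the inclusion.
The strict localizations of $Y_s$ are the fibers over $s$ of the strict localizations of $Y$.
Hence $i_*$ does not change stalks at points of $Y_s$.
So $i_*$ is fully faithful, and the unit $F\to i_*i^*F$ is an isomorphism on stalks at points of $Y_s$.
Inverse image along $(X_s)_\et\to X_\et\to Y_\et$ therefore inverts these units, and this composite factors through the subtopos $(Y_s)_\et$.
For the same reason $(\Spec\kappa(s))_\et$ is a subtopos of $S_\et$.
We obtain a pinned morphism $\phi_s\colon(X_s)_\et\to(Y_s)_\et$ over $(\Spec\kappa(s))_\et$, whose point map is the restriction of $\phi^\flat$ to $X(\bar s)$.
\end{cnstr}

\begin{cnstr}[slices]\label{cnstr:slice}
Let $U\to X$ and $V\to Y$ be \'etale and of finite type, and let $t\in(\phi^*V)(U)$.
The composite
\[
U_\et=(X_\et)_{/U}\longrightarrow(X_\et)_{/\phi^*V}\longrightarrow(Y_\et)_{/V}=V_\et
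\]
is a geometric morphism over $S_\et$.
It is fiberwise pinned, because a point of $V$ is closed in its fiber over $S$ exactly when its image in $Y$ is.
Its point map sends $\bar u\in U^\flat$ to the germ of $t$ at $\bar u$, regarded through \eqref{eq:stalks} as an element of $V^\flat$.
In particular, $\phi$ restricts to any open subsets $U\subset X$ and $V\subset Y$ with $|\phi|(U)\subset V$.
\end{cnstr}

\begin{cnstr}[twists]\label{cnstr:twist}
Suppose that $S=\Spec k$ with $k$ finite.
Then $S_\et$ is the category of continuous $G$-sets for the abelian group $G=\Gal(\kbar/k)$, so $G$ acts on its identity functor.
Composing $\alpha$ with this action changes the isomorphisms $\beta$ of Recollection \ref{rec:points} by one and the same element of $G$.
Hence for every $\sigma\in G$ there is a pinned morphism over $S_\et$ that has point map $\sigma\circ\phi^\flat$ and the same underlying geometric morphism as $\phi$.
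\end{cnstr}

\section{Profinite monomials \& the unit equation}\label{sec:unit}

In \S\ref{subsec:monomials} we count zeros and deduce that a profinite monomial determines its exponents.
In \S\ref{subsec:indep} we prove that incongruent Galois twists are independent.
These two facts are combined with the theorem of Derksen and Masser in \S\ref{subsec:unit}.

\subsection{Profinite monomials}\label{subsec:monomials}

\begin{ntn}
In this section and the next, $k$ is a finite field of characteristic $p$ with $q$ elements, and $k_n\subset\kbar$ is its extension of degree $n$.
We write $G=\Gal(\kbar/k)$, and $\Fr\in G$ for $a\mapsto a^q$.
Two elements of $G$ are \emph{congruent} if they differ by an element of the subgroup $\Fr^\ZZ$.
Put $\Zhat'=\prod_{\ell\ne p}\ZZ_\ell$.
The group $\kbar^\times$ is a $\Zhat'$-module, on which each $\sigma\in G$ acts through a unit of $\Zhat'$.

We let $U$ denote a normal integral affine $k$-scheme of finite type, and we regard elements of $\OO(U)$ as functions $U(\kbar)\to\kbar$.
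The elements that are algebraic over $k$ are called \emph{constant}; they form a finite field $k_U$.
\end{ntn}

\begin{nul}\label{nul:constants}
The scheme $U$ is geometrically integral over $k_U$.
Choose an embedding $k_U\subset\kbar$.
The $\kbar$-points of $U$ over $k_U$ form a subset of $U(\kbar)$ that meets every $G$-orbit.
Two $G$-equivariant functions that agree on this subset are equal.
\end{nul}

\begin{rec}[{\cite[Chapter 2, \S7]{Lan}, \cite{Kah}}]\label{rec:fg}
For a normal integral scheme of finite type over $\ZZ$, the group of units and the Picard group are finitely generated.
In particular $\OO(U)^\times$ is the product of $k_U^\times$ and a free abelian group on generators $f_1,\dots,f_r$.
We write $f^e=f_1^{e_1}\cdots f_r^{e_r}$, and $\|e\|=\max_i|e_i|$ for $e\in\ZZ^r$.
\end{rec}

\begin{dfn}
A \emph{profinite monomial} on $U$ is an element of $\OO(U)^\times\otimes\Zhat'$.
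It can be written uniquely as $cf^e$ with $c\in k_U^\times$ and $e\in(\Zhat')^r$, and it defines a $G$-equivariant function $U(\kbar)\to\kbar^\times$.
The restriction of this function to $U(k_n)$ depends on $e$ only modulo $q^n-1$.
\end{dfn}

\begin{lem}\label{lem:zeros}
Assume that $k_U=k$ and $\dim U\ge1$, and fix generators $g_1,\dots,g_N$ of the $k$-algebra $\OO(U)$.
There is an $\varepsilon>0$ such that the following holds for all large $n$: if $h\in\OO(U)$ is a polynomial in the $g_i$ of degree at most $\varepsilon q^n$, and $h$ vanishes on $U(k_n)$, then $h=0$.
\end{lem}

\begin{proof}
Let $d$ be the dimension and $\delta$ the degree of $U\subset\Aff^N$, and put $Q=q^n$.
Suppose that $h\neq0$ has degree at most $D$.
By B\'ezout's theorem its zero locus in $U_{\kbar}$ is empty, or has pure dimension $d-1$ and degree at most $\delta D$.
By the Schwartz--Zippel inequality, such a variety has at most $\delta DQ^{d-1}$ points with coordinates in $k_n$.
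By the Lang--Weil estimate \cite{LW}, $U(k_n)$ has more than $Q^d/2$ elements for large $n$.
So $\varepsilon=1/(2\delta)$ works.
\end{proof}

\begin{nul}\label{nul:M}
Keep the hypotheses of Lemma \ref{lem:zeros}, and include the $f_i^{\pm1}$ among the generators.
We obtain an integer $M\ge1$ with the following property for all large $n$.
\emph{If a $k$-linear combination of monomials $f^e$, with $e\in\ZZ^r$ and $\|e\|\le q^n/M$, vanishes on $U(k_n)$, then it is zero in $\OO(U)$.}
\end{nul}

\begin{lem}\label{lem:exponents}
A profinite monomial that takes only finitely many values lies in $k_U^\times$.
In particular, a profinite monomial is determined by the function that it defines.
\end{lem}

\begin{proof}
By \ref{nul:constants} we may assume that $k_U=k$, and we may assume that $\dim U\ge1$.
Suppose that $cf^e$ takes finitely many values; we must show that $e=0$.
The group $\Zhat'$ is torsion free, so after passing to a power we may assume that $f^e$ is the constant function $1$.

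Let $n$ be large.
By Dirichlet's box principle there are an integer $a$ with $1\le a\le M^r$ and a vector $e'\in\ZZ^r$ with $\|e'\|\le q^n/M$ such that $e'\equiv ae$ modulo $q^n-1$.
Then $f^{e'}-1$ vanishes on $U(k_n)$, so $e'=0$ by \ref{nul:M}.
Thus $(M^r)!\,e$ is divisible by $q^n-1$ for all large $n$, and hence by every integer prime to $p$.
It follows that $e=0$.
\end{proof}

\subsection{Independence of Galois twists}\label{subsec:indep}

\begin{prp}\label{prp:indep}
Assume that $k_U=k$, and let $\sigma_1,\dots,\sigma_h\in G$ be pairwise incongruent.
If $P\in\OO(U^h)$ vanishes at $(\sigma_1x,\dots,\sigma_hx)$ for every $x\in U(\kbar)$, then $P=0$.
\end{prp}

\begin{proof}
We may assume that $\dim U\ge1$.
Let $K$ be the function field of $U$.
Choose a finite-dimensional $k$-subspace $W\subset\OO(U)$ such that $P\in W^{\otimes h}$, and a basis $w_1,\dots,w_m$ of $W$.

We first claim that the $w_j$ are linearly independent over $K^{q^L}$ for large $L$.
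The dimension of their span over $K^{q^L}$ is nondecreasing in $L$.
So some subfamily is a basis of this span for all large $L$.
The coefficients that express any remaining $w_j$ in this basis are unique, so they lie in $\bigcap_LK^{q^L}=k$.
Hence there is no remaining $w_j$, which proves the claim.

Fix such an $L$.
For integers $0=n_1<\dots<n_h$ with consecutive differences at least $L$, the $k$-linear map
\begin{equation}\label{eq:mult}
W^{\otimes h}\to\OO(U),\qquad v_1\otimes\dots\otimes v_h\mapsto v_1^{q^{n_1}}\cdots v_h^{q^{n_h}}
\end{equation}
is injective.
This follows by induction on $h$.
Indeed, $\sum_jw_j\otimes P_j$ is sent to $\sum_jw_jR_j^{q^{n_2}}$, where $R_j$ is the image of $P_j$ under the map \eqref{eq:mult} for the integers $(n_i-n_2)_{i\ge2}$.

Let $B$ bound the degrees of the $w_j$ in the generators of Lemma \ref{lem:zeros}, and enlarge $L$ so that $hBq^{-L}\le\varepsilon$.
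Identify $G$ with $\Zhat$ by means of $\Fr$.
Replacing $x$ by $\sigma_1^{-1}x$, we may assume that $\sigma_1=0$.
None of the differences $\sigma_i-\sigma_j$ with $i\ne j$ is an integer.
So for a large and sufficiently divisible $n$, none of them is equal modulo $n$ to an integer of absolute value at most $L$.
Let $n_i\in[0,n)$ represent $\sigma_i$ modulo $n$.
After reordering, we have $0=n_1<\dots<n_h\le n-L$, with consecutive differences at least $L$.

Let $R$ be the image of $P$ under \eqref{eq:mult}.
For $x\in U(k_n)$ we have $R(x)=P(\sigma_1x,\dots,\sigma_hx)=0$.
The degree of $R$ is at most $hBq^{n-L}\le\varepsilon q^n$.
So $R=0$ by Lemma \ref{lem:zeros}, and therefore $P=0$.
\end{proof}

\begin{cor}\label{cor:sum}
Let $h_1,\dots,h_m\in\OO(U)$ and $\sigma_1,\dots,\sigma_m\in G$ satisfy $\sum_i\sigma_i\circ h_i=0$ on $U(\kbar)$.
If $\sigma_1$ is not congruent to any $\sigma_i$ with $i>1$, then $h_1$ is constant.
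\end{cor}

\begin{proof}
Embed $k_U$ in $\kbar$.
For each congruence class that occurs, choose a representative $\tau\in\Gal(\kbar/k_U)$ such that every $\sigma_i$ in the class equals $\tau\Fr^j$ for some $j\ge0$.
Then $\sigma_i\circ h_i=\tau\circ h_i^{q^j}$.
Collecting terms gives a relation $\sum_l\tau_l\circ h'_l=0$ in which the $\tau_l$ are pairwise incongruent and $h'_1$ is a power of $h_1$.
Proposition \ref{prp:indep}, applied over $k_U$, shows that $\sum_lh'_l(x_l)=0$ identically in the independent variables $x_l$.
So $h'_1$ is constant.
\end{proof}

An algebraic map out of an irreducible $k$-scheme is \emph{constant} if its image is a closed point.

\begin{lem}\label{lem:twistunique}
Let $Z$ and $Y$ be $k$-schemes of finite type with $Z$ irreducible.
Let $f,f'\colon Z(\kbar)\to Y(\kbar)$ be algebraic, and let $\sigma,\sigma'\in G$.
\begin{enumerate}
\item If $\sigma\in\Fr^\ZZ$ or if $f$ is constant, then $\sigma\circ f$ is algebraic.
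\item If $\sigma\circ f=\sigma'\circ f'$ and $\sigma$ is not congruent to $\sigma'$, then $f$ and $f'$ are constant.
\end{enumerate}
\end{lem}

\begin{proof}
The action of $\Fr$ on $Y(\kbar)$ is induced by the $q$-th power Frobenius, which is a $k$-automorphism of $Y_\perf$.
If $f$ is constant, then $\sigma$ agrees with a power of $\Fr$ on the finite image of $f$.
This proves (1).

For (2), note that $f$ and $f'$ agree on closed points of $Z$.
So we may replace $Z$ by a dense normal affine open $U\subset Z_{\mathrm{red}}$ that both maps send into an affine open $V\subset Y$.
After composing both maps with a power of $\Fr$, we may assume that they are morphisms $U\to V$.
For $g\in\OO(V)$ we have $\sigma\circ(gf)+\sigma'\circ(-gf')=0$, so $gf$ and $gf'$ are constant by Corollary \ref{cor:sum}.
\end{proof}

\subsection{The unit equation}\label{subsec:unit}

We need the following description of the solutions of a linear equation in units.
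It belongs to the same circle of results as the Mordell--Lang theorem of Moosa and Scanlon \cite{MS}.

\begin{thm}[{Derksen--Masser \cite[Theorem 3]{DM}}]\label{thm:DM}
Let $K$ be a field of characteristic $p$.
Let $\Gamma\subset K^\times$ be a finitely generated subgroup that contains every element of $K^\times$ with a positive power in $\Gamma$.
Let $\alpha_0,\dots,\alpha_m\in K^\times$.
Then there are finitely many tuples $(\pi_0,\dots,\pi_h)$ of points of $\PP^m$ with coordinates in $\Gamma$ that have the following property.
Every solution of $\sum_i\alpha_iw_i=0$ with all $w_i\in\Gamma$, and with no vanishing nonempty proper subsum, is of the form
\[
(w_0:\dots:w_m)=\pi_0\,\pi_1^{p^{l_1}}\cdots\pi_h^{p^{l_h}}
\]
for one of these tuples and some integers $l_1,\dots,l_h\ge0$.
Products and powers are taken coordinatewise.
\end{thm}

\begin{nul}\label{nul:DM}
Since $U$ is normal, the theorem applies to $\Gamma=\OO(U)^\times$.
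For a given equation, it provides an integer $h$ and a finite set $\Sigma\subset\Gamma$ such that every ratio $w_i/w_j$ in every solution as above has the form
\[
\gamma_1^{q^{m_1}}\cdots\gamma_h^{q^{m_h}}\qquad\text{with }\gamma_l\in\Sigma\text{ and }m_l\ge0.
\]
Here we have enlarged $\Sigma$ by finitely many powers of its elements, so that the exponents are powers of $q$, and by $1$, so that the number of factors is fixed.
\end{nul}

\begin{thm}[Unit equation]\label{thm:unit}
Let $u$ and $v$ be profinite monomials on $U$ such that $u+v=1$ on $U(\kbar)$.
Then $u=\sigma\circ g$ for some $\sigma\in G$ and $g\in\OO(U)^\times$.
\end{thm}

\begin{proof}
By \ref{nul:constants} we may assume that $k_U=k$.
By Lemma \ref{lem:exponents} we may assume that $u$ takes infinitely many values; in particular $\dim U\ge1$.
Put $\Gamma=\OO(U)^\times$.
Call a function $U(\kbar)\to\kbar^\times$ \emph{split} if it is a finite product of functions $\sigma\circ\gamma$ with $\sigma\in G$ and $\gamma\in\Gamma$.
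The split functions form a group.

\smallskip
\emph{Step 1: an identity between units.}
Take $M$ as in \ref{nul:M}, and put $D=2M^r$, so that
\[
(D+1)^2>M^r(2D+1).
\]
Let $n$ be large, and put $Q=q^n$.
For $0\le a,b\le D$, choose a unit $w_{ab}=c_{ab}f^{e(a,b)}\in\Gamma$ that agrees with $u^av^b$ on $U(k_n)$, where $c_{ab}\in k^\times$ and $e(a,b)\in\{0,\dots,Q-2\}^r$.

Cut $[0,Q-1)^r$ into $M^r$ half-open cubes of side $(Q-1)/M$.
One of the cubes contains $e(a,b)$ for more than $2D+1$ pairs $(a,b)$.
The corresponding polynomials $T^a(1-T)^b$ have degree at most $2D$, so they are linearly dependent over $k$.
Substituting $T=u$, we find a nontrivial $k$-linear combination of the corresponding units $w_{ab}$ that vanishes on $U(k_n)$.
After division by one of these units, all exponent vectors have norm at most $Q/M$.
By \ref{nul:M}, the combination is zero in $\OO(U)$.

Passing to a minimal linearly dependent subfamily, we obtain a subset $I\subset\{0,\dots,D\}^2$ with at least two elements, and a relation
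\begin{equation}\label{eq:relation}
\sum_{(a,b)\in I}\alpha_{ab}w_{ab}=0\qquad\text{in }\OO(U),
\end{equation}
in which all $\alpha_{ab}\in k^\times$ and no nonempty proper subsum vanishes.

\smallskip
\emph{Step 2: some powers $u^N$ and $v^N$ are split.}
The integer $D$ does not depend on $n$, so there are only finitely many possibilities for $I$ and $(\alpha_{ab})$.
Fix an infinite set $\mathcal N$ of factorials $n$ for which these data are the same.
Every $x\in U(\kbar)$ lies in $U(k_n)$ for all large $n\in\mathcal N$.
So \eqref{eq:relation} gives $\sum_I\alpha_{ab}u^av^b=0$ on $U(\kbar)$.
Since $u$ takes infinitely many values,
\[
\sum_{(a,b)\in I}\alpha_{ab}T^a(1-T)^b=0\qquad\text{in }k[T].
\]
It follows that $I$ is not contained in a line.
Otherwise this identity would be a nontrivial polynomial relation over $k$ for a single function $T^{a_1}(1-T)^{b_1}$ with $(a_1,b_1)\neq(0,0)$, and such a function is transcendental over $k$.
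Hence the differences of elements of $I$ generate a subgroup of finite index in $\ZZ^2$.

Let $(a,b)$ and $(a',b')$ be elements of $I$.
Apply \ref{nul:DM} to the equation \eqref{eq:relation}, whose coefficients do not depend on $n\in\mathcal N$.
After passing to an infinite subset of $\mathcal N$, there are units $\gamma_1,\dots,\gamma_h$ independent of $n$ such that
\[
w_{ab}/w_{a'b'}=\gamma_1^{q^{m_1(n)}}\cdots\gamma_h^{q^{m_h(n)}}.
\]
Since $G$ is compact and metrizable, we may also assume that each sequence $\Fr^{m_l(n)}$ converges to some $\sigma_l\in G$.
Evaluating at a point $x\in U(\kbar)$ for large $n$ gives
\[
u(x)^{a-a'}v(x)^{b-b'}=\prod_{l}\sigma_l(\gamma_l(x)).
\]
So $u^{a-a'}v^{b-b'}$ is split.
Therefore $u^N$ and $v^N$ are split for some $N\ge1$.

\smallskip
\emph{Step 3: only one twist occurs.}
We have $(\sigma\Fr^j)\circ\gamma=\sigma\circ\gamma^{q^j}$ for $j\ge0$.
Collecting congruent twists, we can therefore write
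\[
u^N=\prod_{l=1}^h\sigma_l\circ\gamma_l,\qquad v^N=\prod_{l=1}^h\sigma_l\circ\delta_l,
\]
with $\gamma_l,\delta_l\in\Gamma$ and with $\sigma_1,\dots,\sigma_h$ pairwise incongruent.
Let $C\subset\Gm^2$ be the closure of the image of $T\mapsto(T^N,(1-T)^N)$.
It is a geometrically irreducible curve defined over $k$.
Consider the morphism
\[
U^h\to\Gm^2,\qquad(x_1,\dots,x_h)\mapsto\prod_l(\gamma_l(x_l),\delta_l(x_l)).
\]
It sends each point $(\sigma_1x,\dots,\sigma_hx)$ to $(u(x)^N,v(x)^N)\in C$.
By Proposition \ref{prp:indep}, it sends all of $U^h$ into $C$.

Suppose that two of the morphisms $(\gamma_l,\delta_l)\colon U\to\Gm^2$ are nonconstant, say those with $l=1,2$.
Work over $\kbar$.
Let $A$ be the image of $(\gamma_1,\delta_1)$, and let $C'$ be the closure of the image of the product of the remaining factors.
Then $A$ is infinite, $C'$ has positive dimension, and $zC'\subset C$ for all $z\in A$.
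So $zC'=C$ for all $z\in A$, and the stabilizer of $C$ in $\Gm^2$ is infinite.
Hence $C$ is a coset of a one-dimensional subtorus, and some nontrivial character is constant on $C$.
But $T^{Na}(1-T)^{Nb}$ is constant only for $a=b=0$.
This is a contradiction.

So at most one of the factors is nonconstant.
Absorbing the constants, we get $u^N=\sigma\circ\gamma$ for some $\sigma\in G$ and $\gamma\in\Gamma$.

\smallskip
\emph{Step 4: extracting the root.}
The function $\sigma^{-1}\circ u$ is a profinite monomial $cf^e$, and its $N$-th power is $\gamma$.
By Lemma \ref{lem:exponents}, $Ne\in\ZZ^r$.
The group $\Zhat'/\ZZ[1/p]$ is torsion free, so $q^je\in\ZZ^r$ for some $j\ge0$.
Thus $g=\Fr^j\circ\sigma^{-1}\circ u$ lies in $\Gamma$, and $u=(\sigma\Fr^{-j})\circ g$.
\end{proof}

\section{Point maps over finite fields}\label{sec:finite}

In this section $S=\Spec k$, with $k$ finite.
In \S\ref{subsec:kummer} we show that point maps with values in $\Gm$ are profinite monomials.
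In \S\ref{subsec:finitepoint} we apply Theorem \ref{thm:unit} to the point map of an arbitrary pinned morphism.

\subsection{Kummer classes}\label{subsec:kummer}

\begin{lem}\label{lem:kummer}
Let $U$ be a normal integral affine $k$-scheme of finite type, and let $\phi\colon U_\et\to(\Gm)_\et$ be a pinned morphism over $(\Spec k)_\et$.
Then $\phi^\flat\colon U(\kbar)\to\kbar^\times$ is a profinite monomial.
\end{lem}

\begin{proof}
For $m$ prime to $p$, let $T_m$ be the $\mu_m$-torsor on $\Gm$ given by the $m$-th power map.
The sheaf $\mu_m$ is pulled back from $\Spec k$, so $\phi^*T_m$ is a $\mu_m$-torsor on $U$.
The classes of these torsors are compatible as $m$ varies.
The Kummer sequence gives an exact sequence
\[
0\to\OO(U)^\times\otimes\Zhat'\to\lim_m\mathrm H^1(U_\et,\mu_m)\to\lim_m\Pic(U)[m].
\]
The last term vanishes by Recollection \ref{rec:fg}.
So there is a profinite monomial $u$ whose Kummer class modulo $m$ is the class of $\phi^*T_m$, for every $m$.

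Let $x\in U(k_n)$.
By \eqref{eq:stalks}, the stalk of $\phi^*T_m$ at $x$ is the set of $m$-th roots of $\phi^\flat(x)$, compatibly with the actions of $\mu_m(\kbar)$ and $\Gal(\kbar/k_n)$.
So $u(x)$ and $\phi^\flat(x)$ have the same class in $\mathrm H^1(k_n,\mu_m)=k_n^\times/(k_n^\times)^m$.
Taking $m=q^n-1$ gives $u(x)=\phi^\flat(x)$.
\end{proof}

\subsection{Point maps are twisted morphisms}\label{subsec:finitepoint}

\begin{thm}\label{thm:finitepoint}
Let $X$ and $Y$ be $k$-schemes of finite type with $X$ irreducible, and let $\phi\colon X_\et\to Y_\et$ be a pinned morphism over $(\Spec k)_\et$.
Then $\sigma^{-1}\circ\phi^\flat$ is algebraic for some $\sigma\in G$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:descent} we may replace $X$ by the normalization of $X_{\mathrm{red}}$.
So assume that $X$ is normal and integral.
Write $\varphi=\phi^\flat$, and let $y\in Y$ be the image under $|\phi|$ of the generic point of $X$.
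For $g\in\OO_{Y,y}$, the function $g\circ\varphi$ is defined on the $\kbar$-points of a dense open subset of $X$.

\smallskip
\emph{Step 1: for each $g\in\OO_{Y,y}$ there are a dense affine open $U\subset X$, an element $\tau_g\in G$, and a function $h_g\in\OO(U)$ such that $g\circ\varphi=\tau_g\circ h_g$ on $U(\kbar)$.}
If $g(y)$ is $0$ or $1$, then by the continuity of $|\phi|$ the function $g\circ\varphi$ is $0$ or $1$ on a dense open subset.
Otherwise $g$ and $1-g$ define morphisms $V\to\Gm$ on a neighborhood $V$ of $y$.
Choose a dense affine open $U\subset|\phi|^{-1}(V)$.
By Lemma \ref{lem:kummer}, both $g\circ\varphi$ and $1-g\circ\varphi$ are profinite monomials on $U$.
Now apply Theorem \ref{thm:unit}.

\smallskip
\emph{Step 2: the twist can be chosen independently of $g$.}
Let $g,g'\in\OO_{Y,y}$ be such that $h_g$ and $h_{g'}$ are nonconstant.
On a dense affine open we have
\[
\tau_g\circ h_g+\tau_{g'}\circ h_{g'}=\tau_{g+g'}\circ h_{g+g'}.
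\]
If $\tau_g$ and $\tau_{g'}$ were incongruent, then one of them would also be incongruent to $\tau_{g+g'}$.
This would contradict Corollary \ref{cor:sum}.
So there is a $\sigma\in G$ that is congruent to $\tau_g$ whenever $h_g$ is nonconstant.
If $h_g$ is constant, then its values lie in a finite field, and we may change $\tau_g$ so that it too is congruent to $\sigma$.
Hence for every $g\in\OO_{Y,y}$ there is a $j\ge0$ such that $(\sigma^{-1}\circ g\circ\varphi)^{q^j}$ is a regular function on a dense open subset of $X$.

\smallskip
\emph{Step 3: regularity at every point.}
Let $x\in X$ be a closed point, and let $V\subset Y$ be an affine neighborhood of $|\phi|(x)$.
Then $y\in V$.
Choose generators $g_1,\dots,g_N$ of $\OO(V)$.
Replacing $g_i$ by $g_i+1$ where necessary, we may assume that none of them vanishes at $|\phi|(x)$.
Choose an affine neighborhood $U$ of $x$ that $|\phi|$ sends into the locus in $V$ where all the $g_i$ are invertible.

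By Lemma \ref{lem:kummer}, each $u_i=\sigma^{-1}\circ g_i\circ\varphi$ is a profinite monomial on $U$.
By Step 2, there are a dense affine open $U'\subset U$, an integer $j\geq0$, and functions $h_i\in\OO(U')$ with $u_i^{q^j}=h_i$ on $U'(\kbar)$.
The $h_i$ have no zeros, so they are units.
By Lemma \ref{lem:exponents}, the equality $u_i^{q^j}=h_i$ holds in $\OO(U')^\times\otimes\Zhat'$.

Since $U$ is normal, the finitely generated group $\OO(U')^\times/\OO(U)^\times$ is torsion free.
So it embeds in its tensor product with $\Zhat'$, and $\OO(U)^\times$ is a direct summand of $\OO(U')^\times$.
It follows that $h_i\in\OO(U)^\times$, and that $u_i^{q^j}=h_i$ on all of $U(\kbar)$.

Thus $\sigma^{-1}\circ\varphi$ is induced on $U$ by a morphism $U_\perf\to\Aff^N$.
This morphism factors through the closed subscheme $V$, because it does so on closed points and $U_\perf$ is reduced.
The open sets $U$ cover $X$, so $\sigma^{-1}\circ\varphi$ is algebraic.
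\end{proof}

\section{Reconstruction over a noetherian base}\label{sec:base}

We return to an arbitrary noetherian base $S$.
In \S\ref{subsec:spread} we show that point maps are twisted morphisms, and in \S\ref{subsec:rigid} that a geometric morphism is determined by its point map.
The Reconstruction Theorem is proved in \S\ref{subsec:proof}, and \S\ref{subsec:equiv} treats equivalences.

\subsection{Spreading out}\label{subsec:spread}

\begin{prp}\label{prp:spread}
Let $X$ be integral, and let $\eta\in S$ be the image of its generic point.
Let $\phi\colon X_\et\to Y_\et$ be fiberwise pinned.
If the restriction of $\phi^\flat$ to $X_\eta$ is algebraic, then $\phi^\flat$ is algebraic.
\end{prp}

\begin{proof}
Write $\varphi=\phi^\flat$.
The assertion is local on $X$ and $|\phi|$ is continuous, so we may assume that $S$ and $Y$ are affine.
Embed $Y$ as a locally closed subscheme of $\PP^N_S$.
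On $X_\eta$, the map $\varphi$ is induced by a morphism $X'\to Y_\eta$, where $X'\to X_\eta$ is a finite universal homeomorphism.
The image of $X'$ in $X_\eta\times_\eta\PP^N_\eta$ is closed and irreducible.
Let $\Gamma$ be its closure in $X\times_S\PP^N_S$, with the reduced structure.
Then $\Gamma$ is integral, and $\Gamma\to X$ is proper and surjective.

We claim that every $\bar z=(\bar x,\bar y)\in\Gamma(\bar s)$ satisfies $\bar y=\varphi(\bar x)$.
Granting this, $\Gamma$ is contained in $X\times_SY$ by \ref{nul:dense}, and Lemma \ref{lem:descent} applied to $\Gamma\to X$ finishes the proof.

We prove the claim by induction on $\dim\OO_{S,s}$.
It holds for $s=\eta$ by construction, so let $s\ne\eta$.
Let $z\in\Gamma$ be the point underlying $\bar z$.

\smallskip
\emph{Step 1: a one-dimensional generization.}
Since $s\neq\eta$, some element $t$ of the maximal ideal of $\OO_{S,s}$ is nonzero in the domain $\OO_{\Gamma,z}$.
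Choose a prime of $\OO_{\Gamma,z}$ that is maximal among those not containing $t$.
Let $z'\in\Gamma$ be the corresponding point, $Z$ its reduced closure, and $s'$ its image in $S$.
Then $s'$ is a generization of $s$ different from $s$.

Every nonzero prime of the noetherian local domain $\OO_{Z,z}$ contains the nonzero nonunit $t$.
So this ring has only finitely many primes of height one, and therefore has dimension one.
Hence $\OO_{Z,z}/t$ is artinian.
Since $z$ is closed in its fiber, $Z\to S$ is quasifinite at $z$.
It follows that $\kappa(z')$ is finite over $\kappa(s')$, and that $\OO^\sh_{Z,\bar z}$ is finite over $\OO^\sh_{S,\bar s}$ \cite[18.5.11]{EGA}.

Let $B$ be the quotient of $\OO^\sh_{Z,\bar z}$ by a minimal prime.
It is a henselian noetherian local domain of dimension one, and its fraction field is algebraic over $\kappa(s')$.
Embed this fraction field in $\bar\kappa(s')$ over $\kappa(s')$, and let $W$ be the integral closure of $B$ in $\bar\kappa(s')$.
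By the Krull--Akizuki theorem and the henselian property, $W$ is a valuation ring of rank one.
It is also the integral closure of the image of $\OO^\sh_{S,\bar s}$.
Identify its residue field with $\bar\kappa(s)$, compatibly with $\bar z$.

We obtain a morphism $\Spec W\to\Gamma$ with special point $\bar z$.
By induction, its generic point has the form $(\bar x',\varphi(\bar x'))\in\Gamma(\bar s')$.

\smallskip
\emph{Step 2: transporting the specialization.}
The morphism $\Spec W\to X$ defines a specialization from $\bar x'$ to $\bar x$.
It lies over the specialization in $S$ given by $\OO^\sh_{S,\bar s}\to W\subset\bar\kappa(s')$.
Applying $\phi$ and Recollection \ref{rec:points}, we get a specialization from $\varphi(\bar x')$ to $\varphi(\bar x)$ over the same specialization in $S$.
In other words, there is a homomorphism of $\OO^\sh_{S,\bar s}$-algebras
\[
\rho\colon\OO^\sh_{Y,\varphi(\bar x)}\to\bar\kappa(s')
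\]
that induces the point $\varphi(\bar x')$ of $Y$.

Choose a valuation ring $W'$ of $\bar\kappa(s')$ that dominates the image of $\rho$.
It contains the image of $\OO^\sh_{S,\bar s}$, and hence contains $W$.
It is not a field, since $t$ is a nonzero element of its maximal ideal.
As $W$ has rank one, $W'=W$.
So $\rho$ is a local homomorphism into $W$.

The map that $\rho$ induces on residue fields is the inclusion into $\bar\kappa(s)$.
Indeed, this is true on the residue field of $\OO^\sh_{S,\bar s}$, over which $\bar\kappa(s)$ is purely inseparable.
Thus $\rho$ defines an $S$-morphism $\Spec W\to Y$ with generic point $\varphi(\bar x')$ and special point $\varphi(\bar x)$.
Since $\PP^N_S$ is separated over $S$, this morphism coincides with $\Spec W\to\Gamma\to\PP^N_S$.
Hence $\bar y=\varphi(\bar x)$.
\end{proof}

\begin{cor}\label{cor:twisted}
If $X$ is arithmetic and $\phi\colon X_\et\to Y_\et$ is fiberwise pinned, then $\phi^\flat$ is a twisted morphism.
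\end{cor}

\begin{proof}
We may restrict $\phi$ to an irreducible component, and so assume that $X$ is integral.
Let $\eta\in S$ be the image of its generic point, and form $\phi_\eta$ as in Construction \ref{cnstr:fiber}.
If $\kappa(\eta)$ is finite, then $X=X_\eta$, and Theorem \ref{thm:finitepoint} applies to $\phi_\eta$.
Otherwise $\phi_\eta^\flat$ is algebraic by Theorem \ref{thm:known}, and Proposition \ref{prp:spread} applies.
\end{proof}

\subsection{Rigidity}\label{subsec:rigid}

\begin{lem}\label{lem:lift}
Let $U$ be an $S$-scheme of finite type, and let $j\colon V\to Y$ be \'etale and of finite type.
Let $\tau,\tau'\colon U^\flat\to V^\flat$ be twisted morphisms with $j\circ\tau=j\circ\tau'$.
If $\tau$ and $\tau'$ agree at $\bar u\in U^\flat$, then they agree on a Zariski neighborhood of $\bar u$.
\end{lem}

\begin{proof}
There are finitely many irreducible components of $U$, so we may assume that $U$ is irreducible.
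We first write $\tau=\sigma\circ f$ and $\tau'=\sigma\circ f'$, with $f$ and $f'$ algebraic and with the \emph{same} $\sigma$.

If $U$ does not lie over a point with finite residue field, we take $\sigma$ to be the identity.
Otherwise, write $\tau=\sigma\circ f$ and $\tau'=\sigma'\circ f''$ with $f$ and $f''$ algebraic.
If $\sigma$ and $\sigma'$ are incongruent, then $j\circ f''$ is constant by Lemma \ref{lem:twistunique}(2), and so $f''$ is constant because $j$ is quasifinite.
Whether or not they are congruent, $f'=\sigma^{-1}\sigma'\circ f''$ is therefore algebraic by Lemma \ref{lem:twistunique}(1).

Now $j\circ f=j\circ f'$, so $(f,f')$ is a morphism $U_\perf\to V\times_YV$.
The preimage of the diagonal is open and contains $\bar u$.
\end{proof}

\begin{prp}\label{prp:rigid}
Let $X$ be arithmetic, and let $\phi,\psi\colon X_\et\to Y_\et$ be fiberwise pinned.
If $\phi^\flat=\psi^\flat$, then $\phi$ and $\psi$ are isomorphic over $S_\et$.
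\end{prp}

\begin{proof}
Write $\varphi$ for the common point map.
For a sheaf $F$ on $Y$, let $\mathcal G(F)$ be the sheaf on $X$ whose sections over an \'etale $X$-scheme $U$ of finite type are
\[
\mathcal G(F)(U)=\prod_{\bar u\in U^\flat}F_{\varphi(\bar u)}.
\]
Here $\varphi(\bar u)$ is the value of $\varphi$ on the image of $\bar u$ in $X^\flat$.
By \eqref{eq:stalks} and \ref{nul:dense}, taking germs embeds both $\phi^*F$ and $\psi^*F$ in $\mathcal G(F)$, naturally in $F$.
It suffices to show that these two subsheaves are equal.
Indeed, the resulting isomorphism $\phi^*\cong\psi^*$ is then compatible with the structure over $S_\et$, as one checks on stalks at $X^\flat$.

By symmetry we need only show that $\phi^*F\subset\psi^*F$.
Every sheaf is a quotient of a coproduct of sheaves represented by affine schemes \'etale over $Y$.
So we may assume that $F$ is represented by such a scheme $V$.

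Let $t\in(\phi^*V)(U)$ and $\bar u\in U^\flat$.
The stalks of $\phi^*V$ and $\psi^*V$ at $\bar u$ are both $V_{\varphi(\bar u)}$.
So there are an \'etale neighborhood $(U',\bar u')$ of $\bar u$, of finite type, and a section $t'\in(\psi^*V)(U')$ with the same germ at $\bar u'$ as $t$.
By Construction \ref{cnstr:slice}, the families of germs of $t|_{U'}$ and of $t'$ are the point maps of fiberwise pinned morphisms $U'_\et\to V_\et$.
The scheme $U'$ is arithmetic, since its generic points lie over generic points of $X$.
By Corollary \ref{cor:twisted}, the two families are twisted morphisms $U'^\flat\to V^\flat$.
They have the same composite to $Y^\flat$, and they agree at $\bar u'$.
By Lemma \ref{lem:lift} they agree on a neighborhood of $\bar u'$.

As $\bar u$ varies, these neighborhoods cover $U$ by \ref{nul:dense}.
So $t$ is locally a section of $\psi^*V$, and hence is a section of $\psi^*V$.
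\end{proof}

\subsection{The proof of the Reconstruction Theorem}\label{subsec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Corollary \ref{cor:twisted}, the functor $\phi\mapsto\phi^\flat$ takes values in twisted morphisms.
By Lemma \ref{lem:faithful} and Proposition \ref{prp:rigid}, it is fully faithful.

Let $\varphi\colon X^\flat\to Y^\flat$ be a twisted morphism.
Let $Z_1,\dots,Z_m$ be the irreducible components of $X$ that lie over points with finite residue field, and let $Z_0$ be the reduced union of the other components.
On $Z_0$, the map $\varphi$ is algebraic by Lemma \ref{lem:descent}, so it is the point map of a fiberwise pinned morphism.
The same is true on each of $Z_1,\dots,Z_m$, by Construction \ref{cnstr:twist} applied in the relevant fiber.
Put $X'=\coprod_{i=0}^mZ_i$.
We have produced a fiberwise pinned morphism $\phi'\colon X'_\et\to Y_\et$ whose point map is the composite $X'^\flat\to X^\flat\to Y^\flat$.

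The scheme $X'\times_XX'$ is the disjoint union of $Z_0$ and of schemes that lie over points with finite residue field, so it is arithmetic.
The two restrictions of $\phi'$ to it have the same point map.
By Proposition \ref{prp:rigid} they are isomorphic over $S_\et$, and by Lemma \ref{lem:faithful} this isomorphism satisfies the cocycle condition.

The morphism $X'\to X$ is finite and surjective, so it is a morphism of effective descent for \'etale sheaves \cite[Expos\'e VIII, 9.4]{SGA4}.
Hence $\phi'^*$ descends to a functor $\phi^*$ from sheaves on $Y$ to sheaves on $X$.
The isomorphism that exhibits $\phi'$ as a morphism over $S_\et$ descends as well.
Pullback to $X'$ is conservative and preserves colimits and finite limits.
So $\phi^*$ preserves colimits and finite limits, and defines a geometric morphism $\phi$ over $S_\et$ that restricts to $\phi'$.
Since $X'^\flat\to X^\flat$ is surjective, $\phi$ is fiberwise pinned and $\phi^\flat=\varphi$.
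This proves the first assertion.

Admissible morphisms are fiberwise pinned by Lemma \ref{lem:adm}.
Conversely, let $\phi$ be fiberwise pinned.
By the first assertion and Construction \ref{cnstr:twist}, the restriction of $|\phi|$ to an irreducible component $Z$ is the continuous map underlying a morphism $Z_\perf\to Y$.
By Recollection \ref{rec:perf} and Chevalley's theorem, $\phi$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
The minimal objects of a Galois category are the geometric points that lie over closed points.
So by \cite[\S12.1]{BGH}, the functors in question are the pinned geometric morphisms over $(\Spec k)_\et$.
The first statement is then Theorem \ref{thm:main} for $S=\Spec k$.
The second follows from Lemma \ref{lem:twistunique}(2).
\end{proof}

Away from finite fields, Grothendieck's conjecture needs no correction.

\begin{cor}\label{cor:notwist}
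Let $X$ be arithmetic, and assume that no irreducible component of $X$ of positive dimension lies over a point of $S$ with finite residue field.
Then for every $S$-scheme $Y$ of finite type, the groupoid of admissible geometric morphisms $X_\et\to Y_\et$ over $S_\et$ is equivalent to the set $\Hom_S(X_\perf,Y)$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:twistunique}(1), a twisted morphism out of $X$ is algebraic on every irreducible component.
So it is algebraic by Lemma \ref{lem:descent}, and Theorem \ref{thm:main} applies.
\end{proof}

\subsection{Equivalences of \'etale topoi}\label{subsec:equiv}

An equivalence of topoi may twist different components by different elements of $\Zhat$.
We show that all of these twists can be removed at once.

\begin{proof}[Proof of Theorem \ref{thm:invariant}]
An isomorphism $X_\perf\cong Y_\perf$ over $S$ induces an equivalence of \'etale topoi over $S_\et$.
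Conversely, an equivalence $X_\et\simeq Y_\et$ over $S_\et$ induces a homeomorphism over $S$, so both it and its inverse are fiberwise pinned.
By Corollary \ref{cor:twisted}, there is a bijection $\varphi\colon X^\flat\to Y^\flat$ such that $\varphi$ and $\varphi^{-1}$ are twisted morphisms.

Let $s\in S$ have finite residue field.
Consider those intersections of two irreducible components of $X$ that lie over $s$ and have dimension zero.
They have finitely many $\bar s$-points in total, so some open subgroup $H_s\subset G_s$ fixes all of these points.
Since $\Fr^\ZZ$ is dense in $G_s$, every congruence class meets $H_s$.
Choose a representative in $H_s$ for each class, taking the identity for the trivial class.

For each irreducible component $Z$ of $X$, write $\varphi|_Z=\sigma_Z\circ f_Z$ with $f_Z$ algebraic.
If $Z$ lies over a point with finite residue field, we take $\sigma_Z$ to be one of the chosen representatives, which is possible by Lemma \ref{lem:twistunique}(1).
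Otherwise we take $\sigma_Z$ to be the identity.

We claim that $\sigma_Z$ and $\sigma_{Z'}$ act in the same way on $(Z\cap Z')^\flat$.
We may assume that $Z\cap Z'$ is nonempty and that $\sigma_Z\ne\sigma_{Z'}$.
Then $Z\cap Z'$ lies over a point $s$ with finite residue field, and $\sigma_Z$ and $\sigma_{Z'}$ are incongruent.
By Lemma \ref{lem:twistunique}(2), $f_Z$ is constant on each irreducible component of $Z\cap Z'$.
Since $\varphi$ is injective, $Z\cap Z'$ has dimension zero.
So both elements act trivially on its points, and the claim follows.

The $\sigma_Z$ therefore define a bijection $\tau\colon X^\flat\to X^\flat$, and both $\tau$ and $\tau^{-1}$ are twisted morphisms.
The bijection $f=\varphi\circ\tau^{-1}$ restricts to $f_Z$ on each $Z$, so it is algebraic by Lemma \ref{lem:descent}.
Its inverse is a twisted morphism by \ref{nul:compose}.

It remains to show that $f^{-1}$ is algebraic.
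By Lemma \ref{lem:descent}, we need only consider an irreducible component $W$ of $Y$ that lies over a point with finite residue field.
Write $f^{-1}|_W=\sigma\circ g$ with $g$ algebraic.
Then $\sigma\circ(f\circ g)$ is the inclusion of $W$ in $Y$.
By Lemma \ref{lem:twistunique}(2), either $\sigma\in\Fr^\ZZ$ or $W$ is a point.
In both cases $f^{-1}|_W$ is algebraic by Lemma \ref{lem:twistunique}(1).

So $f$ and $f^{-1}$ are both algebraic.
By Recollection \ref{rec:perf}, they define mutually inverse $S$-morphisms between $X_\perf$ and $Y_\perf$.
\end{proof}

\end{document}
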